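# A deterministic sparse Fourier transform in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deterministic sparse Fourier transforms that tolerate noise have so far needed time and samples quadratic in the sparsity $s$. For every signal length $N$ we construct an explicit set of $s^{1+o(1)}\operatorname{polylog}N$ sample positions that works for all signals. From these samples, a deterministic algorithm attains the $\ell_1/\ell_1$ best $s$-term guarantee in time $s^{1+o(1)}\operatorname{polylog}N$, and the $\ell_2/\ell_1$ guarantee in time $s^{3/2+o(1)}\operatorname{polylog}N$. The results extend to Fourier, Chebyshev and cosine product bases in any number of variables.

## 1. Introduction

Write $e(t)=e^{2\pi it}$. Logarithms are to base 2. Let $\operatorname{top}_s(x)$ keep the $s$ largest entries of $x$, and put $\sigma_s(x)_p=\|x-\operatorname{top}_s(x)\|_p$. We want to approximate $x\in\mathbb C^{\mathbb Z_N}$ from a few values of
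$$F(j)=\sum_{\omega\in\mathbb Z_N}x_\omega\, e(\omega j/N),$$
using the same sample positions for every $x$.

The standard guarantees for an output $z$ are $\|x-z\|_1\lesssim\sigma_s(x)_1$, called $\ell_1/\ell_1$, and $\|x-z\|_2\lesssim\sigma_s(x)_1/\sqrt s$, called $\ell_2/\ell_1$. The stronger $\ell_\infty/\ell_1$ and $\ell_2/\ell_2$ guarantees require $\Omega(s^2)$ and $\Omega(N)$ samples, respectively, in this setting [6, 7].

### Previous results

Randomized algorithms run in time $s\operatorname{polylog}N$ [8, 11], but they succeed only with high probability for each fixed signal. The best guarantees I know that hold for all signals are listed below, with polylogarithmic factors omitted.

| Source | Samples | Time | Guarantee | Deterministic sample set |
|---|---|---|---|---|
| Random sampling, e.g. Haviv–Regev [12] | $s$ | $\operatorname{poly}(N)$ | $\ell_2/\ell_1$ | no |
| Iwen [13]; Merhi et al. [16] | $s^2$ | $s^2$ | $\ell_2/\ell_1$ | yes |
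| Li–Nakos [15] | $s^2$ | $s^2$ | $\ell_\infty/\ell_1$ | yes |
| **Theorem 1(a)** | $s^{1+o(1)}$ | $s^{1+o(1)}$ | $\ell_1/\ell_1$ | yes |
| **Theorem 1(b)** | $s^{1+o(1)}$ | $s^{3/2+o(1)}$ | $\ell_2/\ell_1$ | yes |

Choi, Iwen and Volkmer [5], whose paper is our starting point, treat general bounded orthonormal product bases. Their grid is random, and their sample and time bounds grow like $s^3$ and $s^5$. The recent high-dimensional transform of Cheraghchi and Lyu [4] has a per-signal guarantee.

For the Walsh–Hadamard transform, Cheraghchi and Indyk [3] obtain deterministic $\ell_1/\ell_1$ recovery in time $s^{1+\alpha}(\log N)^{O(1/\alpha)}$. They use $\mathbb F_2$-linear lossless condensers. Li and Nakos [15] note that this method does not extend to $\mathbb Z_N$. They also connect subquadratic deterministic $\ell_2/\ell_1$ sampling to explicit Fourier restricted isometries, which they call "possibly out of reach".

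When arbitrary linear measurements are allowed, explicit $\ell_1/\ell_1$ schemes with almost linearly many rows are known [1]. The explicit subquadratic constructions [2, 10, 14], which give $\ell_2/\ell_1$ recovery, need $N$ to be fairly small in terms of $s$. They are not Fourier sampling schemes.

### New results

Time counts arithmetic operations, comparisons and evaluations of $e(\cdot)$.

**Theorem 1.** Let $N\ge2$, $1\le s\le N$ and $0<\varepsilon,\delta\le\frac12$. For some
$$Q=2^{(\log s)^{2/3+o(1)}}\cdot\big(\varepsilon^{-1}\log(N/\delta)\big)^{O(1)},$$
one can construct deterministically, in time $sQ$, a set $\mathcal G\subseteq\mathbb Z_N$ of size at most $sQ$ with the following property.

Let $x\in\mathbb C^{\mathbb Z_N}$ be arbitrary. Suppose the values of $F$ on $\mathcal G$ are given with arbitrary errors of modulus at most $\gamma$. Put
$$\eta=C\gamma\log^2(N/\delta)+\delta\|x\|_1 .$$
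Then an $s$-sparse vector $z$ can be computed deterministically

* **(a)** in time $sQ$, with $\ \|x-z\|_1\le(1+\varepsilon)\,\sigma_s(x)_1+\sqrt s\,\eta$;
* **(b)** in time $s^{3/2}Q$, with $\ \|x-z\|_2\le\sigma_s(x)_2+\varepsilon\,\sigma_s(x)_1/\sqrt s+\eta$;
* **(c)** in time $sQ$, with $\ \|x-z\|_2\le\sigma_s(x)_2+\varepsilon\,\|x\|_1/\sqrt s+\eta$.

A randomized decoder, using the same set $\mathcal G$, attains the bound in (b) in time $sQ$ with probability at least $1-\delta$.

The constants are absolute, and $o(1)$ refers to $s\to\infty$. The algorithms need no information about $x$ or $\gamma$. Since $\sigma_{2s}(x)_2\le\sigma_s(x)_1/\sqrt s$, part (b) with sparsity $2s$ gives the usual $\ell_2/\ell_1$ bound. Section 6 applies the theorem to the setting of [5].

The main ingredient is a hash family built from modular reductions. Let $[\omega]_M$ be the representative of $\omega\bmod M$ in $(-M/2,M/2]$. Say that $\omega\in S$ *collides* under $h$ if $h(\omega)=h(\omega')$ for some other $\omega'\in S$.

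**Theorem 2.** Let $n\ge2$ and $k=2^\kappa$, with $\kappa\ge 0$ an integer. For some $R=n^{O(1)}2^{\kappa^{2/3+o(1)}}$, one can construct in time $R$ a list $\mathcal H_k$ of at most $R$ maps
$$h(\omega)=[\omega]_M\bmod B,\qquad B\le kR,\quad \log M=O(n\log n),$$
with the following property. For every set $S$ of $k$ integers of diameter less than $2^n$, the average over $h\in\mathcal H_k$ of the number of colliding elements is at most $k/50$.

The classical construction [13] uses about $k$ moduli of size about $k$, which is the source of the quadratic cost. Theorem 2 uses only $k^{o(1)}\operatorname{poly}(n)$ maps.

### Ideas and credit

The moduli are products of small primes, selected by Nisan–Wigderson designs [17]. This adapts Trevisan's extractor [21], and its refinements [19, 20], to the Chinese remainder code. The construction suits Fourier sampling because its output is a tuple of residues. Such a tuple is a single residue modulo a product, so it can be measured by aliasing.

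We implement the change of modulus by local interpolation, in the spirit of [16]. The decoder works at all dyadic scales, and at each scale it combines isolation with noise reduction. That idea comes from [9], and a related one appears in [10]. No restricted isometry is needed.

## 2. Proof of Theorem 2

Lists may contain repetitions, and random choices are uniform. $H$ denotes Shannon entropy.

Index the first $2^\ell$ primes as $q_u$, $u\in\{0,1\}^\ell$. A nonzero integer of modulus less than $2^n$ has fewer than $n$ prime divisors. Hence, if $X$ is uniform on $t$ integers of diameter less than $2^n$, then
$$\mathbb E_u\,H(X\bmod q_u)\ \ge\ -\log\big(1/t+n2^{-\ell}\big).\tag{1}$$
Indeed, entropy is at least minus the logarithm of the collision probability. That probability averages at most $1/t+n2^{-\ell}$, and $-\log$ is convex.

We use the following setup twice. Let $J_1,\dots,J_m$ be $\ell$-element subsets of an ordered ground set. Let $y$ be a random 0/1 assignment to the ground set, and put $u_i=y|_{J_i}\in\{0,1\}^\ell$. Then:

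> **(∗)** Conditioned on $y$ outside $J_i$, the string $u_i$ is uniform, and each other $u_j$ is uniform on a subcube $T_j$ of dimension $|J_i\cap J_j|$.

### 2.1 Moduli of almost the right size

**Lemma 3.** Let $n\ge\kappa\ge2$, $k=2^\kappa$ and $\Delta=\kappa^{2/3}\log n$. In time $2^{O(\Delta)}$ one can construct a list of moduli $B\le k2^{O(\Delta)}$ with the following property. For every set $S$ of at most $k$ integers of diameter less than $2^n$, on average at most $k/100$ elements collide modulo $B$.

*Proof.* Adding elements cannot remove collisions, so assume $|S|=k$. Put $\ell=\lceil\kappa^{1/3}\rceil$, and let $2^\beta$ be the largest $q_u$. By Chebyshev's estimate, $\ell\le\beta\le\ell+O(\log\ell)$. Put $m=\lfloor(\kappa-\ell)/\beta\rfloor\le\kappa^{2/3}$.

*The design.* As in [19], we construct $J_1,\dots,J_m$ with
$$\sum_{j<i}2^{|J_i\cap J_j|}\le m\qquad\text{for all }i.\tag{2}$$
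When $r$ sets remain to be chosen, take a fresh copy of $[\ell]\times[\ell]$. Choose the next $\lceil r/3\rceil$ sets as graphs of functions $[\ell]\to[\ell]$ in this copy.

A random graph $J$ and a fixed graph $J'$ satisfy $\mathbb E\,2^{|J\cap J'|}=(1+1/\ell)^\ell<3$. Exhaustive search therefore finds each new set so that its own batch contributes at most $3(\lceil r/3\rceil-1)<r$ to (2). Earlier batches contribute $m-r$. There are $O(\log\kappa)$ batches, so the ground set has size $O(\ell^2\log\kappa)=O(\Delta)$.

*The entropy bound.* Put $B_y=\prod_{i\le m}q_{u_i}\le k$. Let $X$ be uniform on $S$, and let $X_u=X\bmod q_u$.

Fix $i$, and fix $y$ outside $J_i$. Let $Z$ be the tuple of all $X_u$ with $u\in\bigcup_{j<i}T_j$. Whatever $u_i$ is, $Z$ determines $X_{u_1},\dots,X_{u_{i-1}}$. By (2), $Z$ takes at most $2^{\beta m}\le k2^{-\ell}$ values. So the size $t$ of the fibre of $Z$ containing $X$ satisfies $\mathbb E[1/t]\le2^{-\ell}$. Applying (1) on each fibre, and then convexity, gives
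$$\mathbb E_{u_i}H(X_{u_i}\mid X_{u_1},\dots,X_{u_{i-1}})\ \ge\ \mathbb E_uH(X_u\mid Z)\ \ge\ \ell-\log(n+1).$$
Average over the rest of $y$ and sum over $i$. The chain rule gives
$$\mathbb E_y\,H(X\mid X\bmod B_y)\ \le\ \Delta_0:=\kappa-m\big(\ell-\log(n+1)\big).$$
Since $\kappa<\ell+(m+1)\beta$, we have
$$0<\Delta_0\le\ell+\beta+m\big(\beta-\ell+\log(n+1)\big)=O(\Delta).$$

*Removing the remaining collisions.* The conditional entropy above is the expected logarithm of the number of elements of $S$ congruent to $X$ modulo $B_y$. By Markov's inequality, this number exceeds $2^{200\Delta_0}$ with probability at most $1/200$.

Let $q$ be random among the first $\lceil200n2^{200\Delta_0}\rceil$ primes. If the class of $X$ has at most $2^{200\Delta_0}$ elements, then $q$ separates $X$ from the rest of that class except with probability $1/200$. The list of all products $B=B_yq$ has the required properties. ∎

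The factor $\log n$ in $\Delta$ makes Lemma 3 too expensive when $n$ is large. We therefore first shorten the integers.

### 2.2 Shortening the integers

Conditioning on a few randomly chosen members of a family of random variables leaves little entropy in a typical other member, compared with the total. This is the chain-rule argument behind correlation rounding [18]. We need a version with only polynomially many choices.

Let $\psi(\ell)=\max\{(t+3)2^t:(t+1)!\le\ell\}$. This function is nondecreasing and equals $\ell^{o(1)}$.

**Lemma 4.** For integers $\ell,g\ge1$, one can construct in time $2^{O(\ell)}$ a list of sets $I\subseteq\{0,1\}^\ell$, each of size at most $2^{(g+2)\psi(\ell)}$, with the following property. For any finitely valued random variables $(X_u)_{u\in\{0,1\}^\ell}$ of joint entropy at most $H_0$,
$$\mathbb E_I\,\mathbb E_u\,H(X_u\mid X_I)\le2^{-g}H_0 .$$
Here $X_I=(X_v)_{v\in I}$, and $u$ is independent of $I$.

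*Proof.* We define lists $\mathcal F(\ell,g,c)$ recursively, and use $\mathcal F(\ell,g,2)$. If $\ell\le c(g+1)$, the list consists of the single set $\{0,1\}^\ell$.

Otherwise put $m=2^{g+1}$ and $a=\lceil\ell/c\rceil>g+1$. A random function $[\ell]\to[6c]$ agrees with a fixed one in at least $a$ places with probability at most
$$\binom\ell a(6c)^{-a}\le(\mathrm e/6)^a<1/m .$$
So greedy search finds graphs $J_1,\dots,J_m\subseteq[\ell]\times[6c]$ whose pairwise intersections have size at most $a-1$.

Choose $i\in[m]$, an assignment $y$ outside $J_i$, and a set $I'\in\mathcal F(a-1,\,2g+2,\,c+1)$. For $j<i$, let $\pi_j:\{0,1\}^{a-1}\to T_j$ fill the free coordinates of $T_j$ with the first bits of its argument. This map sends the uniform distribution to the uniform distribution. For each choice of $(i,y,I')$, put
$$I=\bigcup_{j<i}\pi_j(I')$$
into the list.

*Entropy.* Complete $y$ at random. By (∗), $u_i$ is uniform and independent of $I$. Moreover,
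$$H(X_{u_i}\mid X_I)\le H(X_{u_i}\mid X_{u_1},\dots,X_{u_{i-1}})+\sum_{j<i}H\big(X_{u_j}\mid X_{\pi_j(I')}\big).$$
For each full assignment $y$, the first term averages over $i$ to at most $H_0/m$, by the chain rule. Each term of the sum has expectation at most $2^{-2g-2}H_0$. This follows from (∗) and the induction hypothesis applied to the family $(X_{\pi_j(v)})_v$. The total is at most $(1/m+m2^{-2g-2})H_0=2^{-g}H_0$.

*Sizes.* At depth $r$ of the recursion, the parameters satisfy
$$c_r=r+2,\qquad g_r+2=2^r(g+2),\qquad 1\le\ell_r\le\ell/(r+1)!.$$
So the recursion stops at a depth $t$ with $(t+1)!\le\ell$. The logarithm of the size of any nonempty $I$ is at most
$$\sum_{r<t}(g_r+1)+\ell_t\le(t+3)2^t(g+2).$$
The logarithm of the length of the list is at most
$$\sum_{r<t}(g_r+1+6c_r\ell_r)\le\ell\sum_{r\ge0}\frac{6r+13}{(r+1)!}=O(\ell).$$
The searches also take time $2^{O(\ell)}$. ∎

### 2.3 Completing the proof

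If $k\le n$, let $M=B$ range over the first $50kn$ primes. Each element then collides with probability at most $1/50$.

Suppose $k>n$. Apply Lemma 4 with $\ell=\lceil\log4n\rceil\le\kappa+2$ and $g=\lceil\log(250\kappa)\rceil$. For each $I$ put $M_I=\prod_{u\in I}q_u$. This gives $n^{O(1)}$ moduli, with $\log M_I=O(\ell|I|)$. That quantity is both $O(n\log n)$ and at most $2^{\kappa^{o(1)}}$.

Let $X$ be uniform on $S$ and $X_u=X\bmod q_u$. By the Chinese remainder theorem and Lemma 4,
$$\mathbb E_I\,\mathbb E_u\,H(X_u\mid X\bmod M_I)\le1/250 .$$
On a residue class containing at least two elements of $S$, (1) gives average entropy at least $\log(4/3)>0.4$. Hence $X$ collides modulo $M_I$ with probability at most $1/100$.

Now apply Lemma 3 with $n$ replaced by $n'=\max(\kappa,\lceil\log\max_IM_I\rceil)$. Since $\log n'\le\kappa^{o(1)}$, we have $\Delta\le\kappa^{2/3+o(1)}$. For each $I$, the set $\{[\omega]_{M_I}:\omega\in S\}$ satisfies the hypothesis of that lemma. So reduction modulo $B$ makes on average at most $k/100$ further elements collide. Let $\mathcal H_k$ consist of the maps given by all pairs $(M_I,B)$. ∎

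## 3. From samples to hash tables

### 3.1 Local interpolation

Let $L=\lceil C_0\log(N/\delta)\rceil$ for a large absolute constant $C_0$. Let $V$ be a sum of $L$ independent variables, each uniform on $[-\frac1{2L},\frac1{2L}]$. Define
$$W(u)=\Pr\big[|u-V|\le\tfrac12\big],\qquad \Phi(t)=\int W(u)e(ut)\,du=\operatorname{sinc}(t)\operatorname{sinc}(t/L)^L,$$
where $\operatorname{sinc}t=\sin(\pi t)/(\pi t)$.

The function $W$ is a continuous nonnegative spline that can be evaluated in $\operatorname{poly}(L)$ operations. It vanishes for $|u|\ge1$ and satisfies $\sum_{i\in\mathbb Z}W(u+i)=1$. By the symmetry of $V$, it is at least $\frac12$ for $|u|\le\frac12$.

**Lemma 5.** For integers $M\ge1$ and $\omega$, and real $t$,
$$\sum_{i\in\mathbb Z}\Phi(Mt-i)\,e(\omega i/M)=\sum_{\lambda\equiv\omega\ (M)}W(\lambda/M)\,e(\lambda t).\tag{3}$$
For every real $T$,
$$\sum_{|T-i|>L}|\Phi(T-i)|\le2^{-L},\qquad\sum_{|T-i|\le L}|\Phi(T-i)|\le\Lambda=O(\log L).\tag{4}$$

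*Proof.* The continuous 1-periodic function $u\mapsto\sum_jW(u+j)e((u+j)T)$ has $i$-th Fourier coefficient $\Phi(T-i)$. These coefficients are summable. Evaluating the Fourier series at $u=\omega/M$, with $T=Mt$, gives (3).

The first sum in (4) is at most
$$2\pi^{-L-1}\sum_{j\ge0}L^L(L+j)^{-L-1}\le4\pi^{-L-1}/L\le2^{-L}.$$
The second bound follows from $|\Phi(t)|\le\min(1,1/|t|)$. ∎

Let $\Omega=\{-N+1,\dots,N-1\}$ and $n=\lceil\log2N\rceil$. Define the *lift* $\tilde v\in\mathbb C^\Omega$ of $v\in\mathbb C^{\mathbb Z_N}$ by
$$\tilde v_\omega=W(\omega/N)\,v_{\omega\bmod N}.$$
Let $\operatorname{fold}:\mathbb C^\Omega\to\mathbb C^{\mathbb Z_N}$ add up the at most two entries in each residue class. Then $\operatorname{fold}\tilde v=v$ and $\|\tilde v\|_1=\|v\|_1$.

By (3) with $M=N$,
$$f(t):=\sum_{\omega\in\Omega}\tilde x_\omega e(\omega t)=\sum_i\Phi(Nt-i)F(i).$$
Both $|F|$ and $|f|$ are bounded by $\|x\|_1$. By (4), any value $f(t)$ can therefore be computed from $2L+1$ noisy samples of $F$, with error at most $\Lambda\gamma+2^{-L}\|x\|_1$.

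### 3.2 The tables

For $h\in\mathcal H_k$ with moduli $(M,B)$, define
$$A(b,\omega)=\sum_{\lambda\equiv\omega\ (M),\ \ \lambda\equiv b\ (B)}W(\lambda/M)\qquad(b\in\mathbb Z_B,\ \omega\in\Omega).$$
Each column of $A$ has at most two nonzero entries, and
$$A\ge0,\qquad\sum_bA(b,\omega)=1,\qquad A(h(\omega),\omega)\ge\tfrac12.\tag{5}$$

Given also a prime $q$, the *table* of $v\in\mathbb C^\Omega$ for the pair $(h,q)$ has *cells* $(b,a)\in\mathbb Z_B\times\mathbb Z_q$. Each cell holds the $n+1$ numbers
$$Y_j(v;b,a)=\sum_{\omega\equiv a\ (q)}A(b,\omega)\,v_\omega\,e(\omega/2^j),\qquad0\le j\le n .$$
By (3), for $0\le b'<B$ and $0\le a'<q$,
$$\sum_i\Phi\Big(\frac{Mb'}B-i\Big)\,f\Big(\frac iM+\frac{a'}q+2^{-j}\Big)=\sum_{b,a}Y_j(\tilde x;b,a)\,e\Big(\frac{bb'}B+\frac{aa'}q\Big).$$
Truncating by (4), we compute each left side from $(2L+1)^2$ samples of $F$, with error at most
$$\gamma'=\Lambda^2\gamma+(\Lambda+1)2^{-L}\|x\|_1.$$
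An FFT on $\mathbb Z_B\times\mathbb Z_q$ then gives the table of $\tilde x$, up to errors $\xi_j(b,a)$. By Parseval's identity,
$$\sum_{b,a}\max_j|\xi_j(b,a)|^2\le\nu^2,\qquad\text{where }\nu=\sqrt{n+1}\,\gamma'.\tag{6}$$
This takes $Bq\cdot\operatorname{poly}(L,\log Bq)$ time and samples. The sample positions do not depend on $x$.

For a known vector $z$, each nonzero entry affects at most four cells of the table of $\tilde z$. Subtracting gives the table of the residual
$$r=\tilde x-\tilde z,\qquad\|r\|_1=\|x-z\|_1,$$
with the same errors $\xi_j$. The subtraction takes $\|z\|_0\operatorname{poly}(L)$ operations.

## 4. Estimation at one scale

Write $v_k^*$ for the $k$-th largest modulus of an entry of $v$. It is zero if $v$ has fewer than $k$ entries.

**Lemma 6.** Let $P$ be a finite nonempty set of primes. Suppose the tables of $r$ for all $(h,q)\in\mathcal H_k\times P$ are given, with errors satisfying (6). In time nearly linear in their total size, one can compute $u\in\mathbb C^\Omega$, as a list of nonzero entries, such that
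$$(r-u)^*_k\le6\theta,\qquad\text{where }\ \theta=\frac{25\,n\,\|r\|_1}{k\,|P|}+\frac{5\nu}{\sqrt k}.$$

*Proof.* For a pair $(h,q)$, call $(h(\omega),\omega\bmod q)$ the *home cell* of $\omega$. Put $\zeta=A(h(\omega),\omega)\,r_\omega$. The observed entries $y_j$ of the home cell satisfy
$$|y_j-\zeta\,e(\omega/2^j)|\le E(\omega):=E_1(\omega)+E_2(\omega),$$
where
$$E_1(\omega)=\sum_{\omega'\ne\omega,\ \omega'\equiv\omega\ (q)}A(h(\omega),\omega')\,|r_{\omega'}|,\qquad E_2(\omega)=\max_j|\xi_j(h(\omega),\omega\bmod q)| .$$

*Step 1: decoding one table.* In each cell, build a residue modulo $2^n$ bit by bit. Given the residue $\rho\in[0,2^{j-1})$ found so far, set the next bit to $0$ if
$$|y_j-e(\rho/2^j)y_0|<|y_j+e(\rho/2^j)y_0|,$$
and to $1$ otherwise. If the result is the residue of some $\omega\in\Omega$ whose home cell is this cell, set $u^{h,q}_\omega=y_0/A(h(\omega),\omega)$. All other entries of $u^{h,q}$ are zero.

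We claim that for every $\omega$,
$$|u^{h,q}_\omega-r_\omega|\le4E(\omega).\tag{7}$$
If the home cell outputs $\omega$, the error is at most $2E(\omega)$ by (5).

Next, if $\rho\equiv\omega\pmod{2^{j-1}}$, then $e(\omega/2^j)=\pm e(\rho/2^j)$ according to the next bit of $\omega$. In the test, the side corresponding to the correct bit is at most $2E(\omega)$. The other side is at least $2|\zeta|-2E(\omega)$. So the cell outputs $\omega$ whenever $|\zeta|>2E(\omega)$. If it does not output $\omega$, then $|r_\omega|\le2|\zeta|\le4E(\omega)$. This proves (7).

*Step 2: few frequencies are often disturbed.* Call $\omega$ *exceptional* if $\Pr_{h,q}[E(\omega)>\theta]>1/10$. Suppose there is a set $S$ of $k$ exceptional frequencies. Choose $\omega\in S$, $h$ and $q$ independently at random. Let $\chi$ indicate that $\omega$ does not collide in $S$ under $h$. Theorem 2 gives $\Pr[\chi=0]\le1/50$.

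For fixed $h$, the non-colliding elements have distinct values $h(\omega)$. Two distinct frequencies are congruent modulo $q$ with probability at most $n/|P|$. Hence (5) and (6) give
$$\mathbb E[\chi E_1]\le\frac{n\|r\|_1}{k|P|},\qquad\mathbb E[\chi E_2^2]\le\frac{\nu^2}k .$$
By Markov's inequality,
$$\Pr[E(\omega)>\theta]\le\tfrac1{50}+\tfrac1{25}+\tfrac1{25}=\tfrac1{10}.$$
This contradicts the choice of $S$. So fewer than $k$ frequencies are exceptional.

*Step 3: medians.* Let $u_\omega$ be the median of $u^{h,q}_\omega$ over all pairs $(h,q)$, taken separately for real and imaginary parts. If $\omega$ is not exceptional, (7) gives $|u_\omega-r_\omega|\le4\sqrt2\,\theta\le6\theta$. Each cell produces at most one nonzero entry. Sorting these entries, and counting the zeros implicitly, computes all the medians. ∎

## 5. Proof of Theorem 1

### 5.1 The sample set

Let $K$ be the least power of two with $K\ge4s$, and put $\mu=10^{-6}\varepsilon/(1+\log K)$. For $k=1,2,4,\dots,K$ and $p\in\{1,2\}$, let $P_{k,p}$ consist of the first
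$$\big\lceil(n/\mu)\,(K/k)^{1-1/p}\big\rceil$$
primes. Note that $P_{k,1}\subseteq P_{k,2}$.

Let $\mathcal G$ consist of the positions that Section 3 uses for the pairs in $\mathcal H_k\times P_{k,2}$, over all these $k$. Let $R$ be the largest of the corresponding values in Theorem 2. The number of cells at scale $k$ is at most
$$R\cdot kR\cdot\sum_{q\in P_{k,2}}q=O\big(kR^2|P_{k,2}|^2\log|P_{k,2}|\big)\le sR^2\,(n/\varepsilon)^{O(1)} .$$
So $|\mathcal G|\le sQ$, and both $\mathcal G$ and all the tables are computed in time $sQ$. Below we enlarge $Q$ by factors of the permitted form without comment.

### 5.2 Merging the scales

Let $\|v\|_{p,m}=\|\operatorname{top}_m(v)\|_p$. We use the standard pruning inequality
$$\|x-\operatorname{top}_s(v)\|_p\le\sigma_s(x)_p+2\|x-v\|_{p,2s}.\tag{8}$$
To prove it, let $S$ and $T$ index the $s$ largest entries of $x$ and $v$. Let $v'$ equal $v$ on $S\cup T$ and $x$ elsewhere, so that $\|x-v'\|_p\le\|x-v\|_{p,2s}$. Then
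$$\|v'-\operatorname{top}_s(v)\|_p=\|v'_{T^c}\|_p\le\|v'_{S^c}\|_p\le\sigma_s(x)_p+\|x-v'\|_p,$$
and (8) follows from the triangle inequality.

**Proposition 7.** Given $p\in\{1,2\}$ and any vector $z$, one can compute in time $(s+\|z\|_0\,s^{1-1/p})\,Q$ an $s$-sparse vector $z'$ with
$$\|x-z'\|_p\le\sigma_s(x)_p+\frac\varepsilon2\,s^{1/p-1}\|x-z\|_1+\frac14\,s^{1/p-1/2}\,\eta .$$

*Proof.* Form the tables of $r=\tilde x-\tilde z$ for $\mathcal H_k\times P_{k,p}$ at every scale. There are at most $s^{1-1/p}Q$ tables, so the subtraction fits in the stated time. The remaining steps take time $sQ$.

Lemma 6 gives vectors $u^{(k)}$ with
$$(r-u^{(k)})_k^*\le6\Theta k^{-1/p},\qquad\text{where }\ \Theta=25\mu K^{1/p-1}\|r\|_1+5K^{1/p-1/2}\nu .$$
Large scales are accurate but have many exceptions. Small scales are less accurate but have few. We let each scale correct the next larger one:
$$w^{(K)}=u^{(K)},\qquad w^{(k)}=w^{(2k)}+\operatorname{top}_{3k}\big(u^{(k)}-w^{(2k)}\big),\qquad w=w^{(1)} .$$

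Put $a_k=(r-u^{(k)})_k^*$ and $b_k=(r-w^{(k)})_k^*$. Fewer than $3k$ entries of $u^{(k)}-w^{(2k)}$ exceed $a_k+b_{2k}$ in modulus. Hence $\|u^{(k)}-w^{(k)}\|_\infty\le a_k+b_{2k}$, and so $b_k\le2a_k+b_{2k}$. Summing the geometric series gives $b_k\le42\,\Theta k^{-1/p}$.

The vectors $w$ and $w^{(k)}$ differ in at most $3(k-1)$ places, so $(r-w)^*_{4k-3}\le b_k$. Given $j\le K$, take the largest power of two $k$ with $4k-3\le j$. Then $j/8<k\le K$, and so
$$(r-w)_j^*\le336\,\Theta j^{-1/p}.$$
Summing $p$-th powers gives $\|r-w\|_{p,K}\le336\,\Theta\,(1+\log K)$.

Let $v=z+\operatorname{fold}w$ and $z'=\operatorname{top}_s(v)$. Since $x-v=\operatorname{fold}(r-w)$, we have $\|x-v\|_{p,2s}\le2\|r-w\|_{p,4s}$. By (8),
$$\|x-z'\|_p\le\sigma_s(x)_p+1344\,\Theta\,(1+\log K).$$
By the choice of $\mu$, the first term of $\Theta$ contributes at most $\frac\varepsilon2s^{1/p-1}\|x-z\|_1$. The second term contributes
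$$s^{1/p-1/2}\cdot O(n^{3/2})\big(\Lambda^2\gamma+(\Lambda+1)2^{-L}\|x\|_1\big).$$
This is at most $\frac14s^{1/p-1/2}\eta$ if $C_0$, and then $C$, are chosen large enough. ∎

### 5.3 Conclusion

**(a)** Start from $z=0$ and apply Proposition 7 with $p=1$, repeating $\lceil\log(1/\delta)\rceil$ times. The final error is at most
$$\frac{\sigma_s(x)_1+\sqrt s\,\eta/4}{1-\varepsilon/2}+\delta^2\|x\|_1\le(1+\varepsilon)\sigma_s(x)_1+\sqrt s\,\eta .$$

**(b)** Apply Proposition 7 once, with $p=2$, to the output of (a).

**(c)** Apply it once with $p=2$ and $z=0$.

**The randomized decoder.** In the last pass of (b), use only $O(\log(N/\delta))$ independent random pairs $(h,q)$ at each scale. By Hoeffding's inequality and a union bound, the following holds with probability at least $1-\delta$. At every scale, every non-exceptional $\omega\in\Omega$ has $E(\omega)\le\theta$ for more than half of the chosen pairs. This is all that Step 3 of Lemma 6 needs. Only the chosen tables are updated, so the time is $sQ$. ∎

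## 6. Functions of many variables

Consider an orthonormal product basis $T_{\mathbf n}(\xi)=\prod_{j=1}^DT_{j,n_j}(\xi_j)$, as in [5]. Let $N\ge2$, and let each factor be one of the following systems:

* Fourier: $e(n\xi)$, with $|n|<N$;
* Chebyshev: $1$ and $\sqrt2\cos(n\arccos\xi)$, with $0<n<N$;
* cosine: $1$ and $\sqrt2\cos(\pi n\xi)$, with $0<n<N$.

Let $\mathcal I$ consist of the indices with at most $d$ nonzero non-Fourier entries, where $d$ is at most the number of non-Fourier factors. For a purely Fourier basis, $d=0$ and all indices are allowed.

**Corollary 8.** Let $1\le s\le|\mathcal I|$, $0<\delta\le\frac12$ and $s'=2^ds$. For some $Q'=(s')^{o(1)}(D\log(N/\delta))^{O(1)}$, there is an explicit grid of at most $s'Q'$ points with the following property. Suppose that
$$\sup\Big|f-\sum_{\mathbf n\in\mathcal I}c_{\mathbf n}T_{\mathbf n}\Big|\le\gamma,$$
and put $\eta=C\gamma D^2\log^2(N/\delta)+\delta\|c\|_1$. From the values of $f$ on the grid, an $s$-sparse vector $a$ can be computed deterministically

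* in time $s'Q'$, with $\ \|c-a\|_1\le2^{d/2}\big(4\sigma_s(c)_1+2\sqrt s\,\eta\big)$;
* in time $(s')^{3/2}Q'$, with $\ \|c-a\|_2\le3\sigma_s(c)_2+\sigma_s(c)_1/\sqrt s+2\eta$.

*Proof.* Substitute $\xi_j=t_j$, $\xi_j=\cos2\pi t_j$ or $\xi_j=2\operatorname{dist}(t_j,\mathbb Z)$, according to the type of factor. Each $T_{\mathbf n}$ becomes a trigonometric polynomial with at most $2^d$ terms. Its frequencies lie in $(-N,N)^D$, and its coefficient vector has unit $\ell_2$ norm. Different indices give disjoint sets of frequencies.

Put $N'=(2N)^D$, and restrict to the points $t=i\,(1,2N,\dots,(2N)^{D-1})/N'$ with $i\in\mathbb Z_{N'}$. The map $\mathbf m\mapsto\sum_jm_j(2N)^{j-1}\bmod N'$ is injective on the integer points of $(-N,N)^D$. We thus obtain a signal on $\mathbb Z_{N'}$ with spectrum $x=Uc$ and sample errors at most $\gamma$. The columns of $U$ are disjointly supported unit vectors, each with at most $2^d$ nonzero entries. Hence
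$$\sigma_{s'}(x)_2\le\sigma_s(c)_2,\qquad\sigma_{s'}(x)_1\le2^{d/2}\sigma_s(c)_1,\qquad\|x\|_1\le2^{d/2}\|c\|_1 .$$

Apply Theorem 1 with length $N'$, sparsity $s'$, $\varepsilon=\frac12$, and $2^{-d}\delta$ in place of $\delta$. Given its output $z$, return $a=\operatorname{top}_s(U^*z)$. We have $U^*U=I$, and $U^*$ is a contraction in both $\ell_1$ and $\ell_2$. So (8) gives $\|c-a\|_p\le\sigma_s(c)_p+2\|x-z\|_p$. Parts (a) and (b) of Theorem 1 now give the two bounds. ∎

For Fourier, Chebyshev and cosine product bases, [5] uses about $4^ds^3$ random points and $4^d(s^5+s^3N)$ operations, up to factors polynomial in $D$ and logarithms. The tail terms in its $\ell_2$ error are $\sqrt s\,\sigma_s(c)_2+\sigma_s(c)_1$. The second bound of Corollary 8 reduces these terms by a factor $\sqrt s$. Its grid is explicit, and matches the size $2^ds$ used by random compressive sensing up to the factor $Q'$.

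## 7. What remains open

The constants and logarithmic exponents are large, so these results are asymptotic. Three questions remain.

1. Can the factor $s^{o(1)}$ be made polylogarithmic?
2. Can part (b) of Theorem 1 be achieved deterministically in almost linear time? The only slower step is the single subtraction of an $s$-sparse vector from all the tables.
3. Do comparable bounds hold for Legendre bases, or for general bounded orthonormal product bases? Our proof uses aliasing and does not cover them.
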